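\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true, linktoc=all]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\fl}{{\mathfrak l}}
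\newcommand{\rD}{{\rm D}}
\newcommand{\rT}{{\rm T}}
\newcommand{\cpH}{{}^p\mathcal{H}}
\newcommand{\Perf}{{\rm Perf}}
\newcommand{\Chow}{{\rm Chow}}
\newcommand{\Ch}{{\rm Ch}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Ram}{{\rm Ram}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Moduli of perverse sheaves in characteristic $p>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct moduli spaces of \'etale perverse sheaves with finite coefficients on a smooth projective variety of any dimension in characteristic $p>0$, with no restriction on the ramification. These spaces are quasi-projective, and the characteristic cycle is an affine morphism from them to a Chow variety. The proof combines the Brylinski-Radon transform with the Cartier operator. We also obtain a numerical criterion for characteristic cycles to commute with specialization, and a microlocal descent theorem over parameter spaces which need not be proper.
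\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Beilinson \cite{B} and Saito \cite{Sai} attached to a constructible \'etale sheaf on a smooth variety its singular support and its characteristic cycle. One would like to know how much of a perverse sheaf these invariants remember. Over $\bbC$, and with finite coefficients, only finitely many perverse sheaves have a given characteristic cycle. In characteristic $p$ this fails already on the projective line, where Artin-Schreier sheaves move in families. In their work on the Brylinski-Radon transform, Patel and Shuddhodan found a constraint on such families: a simple perverse sheaf cannot move over a proper, simply connected variety while its singular support stays fixed \cite[Proposition 3.1]{PS}. We show that perverse sheaves have a moduli space, and that those with a given characteristic cycle form an \emph{affine} variety.

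\subsection{Summary of results}

\subsubsection{Characteristic cycles and families}\label{setup}
Fix an algebraically closed field $k$ of characteristic $p>0$ and a finite field $\Lambda$ of characteristic $\ell\neq p$. All sheaves have coefficients in $\Lambda$, all functors are derived, and Tate twists are omitted. The letter $K$ denotes an algebraically closed extension of $k$.

Let $X$ be a smooth connected projective variety of positive dimension over $k$. Choose an embedding $X\subset\bbP=\bbP^n$ such that
\begin{equation}\label{jets}
H^0(\bbP,\cO(1))\longrightarrow \cO_X(1)/\mathfrak m_x^2\oplus\cO_X(1)/\mathfrak m_y^2
\end{equation}
is surjective for all points $x\neq y$ of $X$. The third Veronese re-embedding of any embedding will do. Note that $X\ne\bbP$ and $n\geq3$.

Let $Q\subset\bbP\times\check\bbP$ be the incidence variety, identified with the projectivization of $\rT^*\bbP$. Let $\Chow$ be the Chow variety of effective $(n-1)$-cycles on $Q$; its connected components are projective. We regard a perverse sheaf $F$ on $X_K$ as a sheaf on $\bbP_K$, and write $\Ch(F)\in\Chow(K)$ for the projectivization of its characteristic cycle. This carries the same information as the cycle $CC(F)$ on $\rT^*X_K$. The \emph{degree} of $F$ is
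\[
\deg F=\chi(X_K,F)-2\chi(X_K\cap H,F)+\chi(X_K\cap H\cap H',F),
\]
where $H,H'$ are general hyperplanes. It counts the vanishing cycles of a general pencil, Swan conductors included.

\'Etale sheaves do not see universal homeomorphisms, so their moduli problem lives on perfect schemes. Let $\Perf$ be the category of perfections of separated $k$-schemes of finite type. A \emph{family} over a $k$-scheme $S$ is an object $F\in\rD^b_c(X_S)$ which is universally locally acyclic (ULA) over $S$ and has perverse geometric fibres $F_s$. We call it \emph{flat} if $s\mapsto\deg F_s$ is locally constant. For $S\in\Perf$, let $\cM(S)$ be the groupoid of flat families over $S$.

\subsubsection{Main result}

\begin{thm}\label{main}
In the above setting the following hold.
\begin{enumerate}[(1)]
\item For any family $F$ over $S\in\Perf$, the function $s\mapsto\deg F_s$ is lower semicontinuous. The family is flat if and only if $s\mapsto\Ch(F_s)$ is induced by a morphism $S\to\Chow$.
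\item $\cM$ is a separated Deligne-Mumford stack on $\Perf$. More precisely, $\Chow$ is covered by affine open subsets whose inverse images in $\cM$ have the form $[N/\GL_m(\Lambda)]$, with $N\in\Perf$ affine.
\item $\cM$ has a coarse moduli scheme $M$, and $\Ch\colon M\to\Chow$ is an affine morphism. The inverse image of each connected component of $\Chow$ is the perfection of a quasi-projective $k$-scheme.
\end{enumerate}
\end{thm}

By (1), a family is flat exactly when the cycles $CC(F_s)$ commute with specialization. Thus $\cM$ does not depend on the embedding of $X$. The flatness condition cannot be dropped: for $X=\bbP^2$, arbitrary families have no coarse moduli scheme (Example \ref{nonflat}). The fibres of $\Ch$ can have arbitrarily large dimension (Example \ref{fibres}).

Affineness has the following two consequences.

\begin{cor}\label{descent}
Let $S$ be a smooth connected variety with $H^0(S,\cO_S)=k$. Let $G$ be a perverse sheaf on $X\times S$ with $SS(G)\subset C\times\rT^*_SS$, where $C\subset\rT^*X$ is closed and conical of dimension $\dim X$. Then, after a connected finite \'etale cover of $S$, the complex $G[-\dim S]$ is the pullback of a perverse sheaf on $X$.
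\end{cor}

\begin{cor}\label{extension}
Let $S$ be the perfection of a smooth variety, and let $S_0\subset S$ be open with complement of codimension at least $2$. A flat family over $S_0$ extends to a flat family over $S$ if and only if the associated morphism $S_0\to\Chow$ extends to $S$.
\end{cor}

\subsection{Comparison with previous work}

\begin{enumerate}[(1)]
\item The criterion \cite[Proposition 3.1]{PS} concerns simple perverse sheaves and smooth proper fibrations. Corollary \ref{descent} concerns only products with $X$ projective, but it allows all perverse sheaves and replaces properness by $H^0(S,\cO_S)=k$. Example \ref{fibres} shows that this hypothesis is optimal.

\item ULA families of perverse sheaves were studied by Hansen and Scholze \cite{HS}, and we use their results throughout. Moduli of perverse sheaves in the topological setting are studied in \cite{HPT} and \cite{LP}. Those spaces are defined over the coefficient ring and parametrize monodromy data. Here the coefficients are fixed, $M$ is defined over $k$, and what moves is the position of the singularities together with the wild ramification.

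\item For wild covers of curves and of the punctured disc, moduli spaces were constructed by Harbater \cite{Har}, Pries \cite{Pr}, Zhang \cite{Zh} and Tonini-Yasuda \cite{TY1} when the group is a $p$-group, or an extension of a tame cyclic group by a $p$-group. For arbitrary groups over the punctured disc, \cite{TY2} gives a moduli space up to constructible decomposition. The monodromy groups of perverse sheaves are arbitrary, and our construction does not use Artin-Schreier theory.

\item For curves, Theorem \ref{main}, (1) is essentially the theorem of Deligne and Laumon \cite{Lau}. In higher dimension, Hu and Yang \cite{HY} proved that characteristic cycles are generically constant in families, and that they are not semicontinuous as cycles. Part (1) says that a single integer detects whether they specialize correctly.

\item Bounds on Betti numbers in terms of ramification, and finiteness theorems for perverse sheaves over finite fields, are proved in \cite{SFFK} and \cite{HT}. Theorem \ref{main}, (2) gives boundedness in the geometric sense: the perverse sheaves for which $\Ch(F)$ has bounded degree are the fibres of one family of finite type.
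\end{enumerate}

\subsection{Idea of the proof}

\subsubsection{Proof of Theorem \ref{main}, (1)}
Following Beilinson's basic lemma \cite[Lemma 3.3]{B87}, we assemble the Brylinski-Radon transforms \cite{Br} in codimensions one and two into an exact functor $\cB$. Generically, $\cB F$ is a local system of rank $\deg F$. Under specialization its generic stalk is replaced by the invariants of a pro-$p$ group. Hence the degree is preserved only if this group acts trivially. In that case the theorem of Deligne and Laumon applies to the generic pencil, whose conductor divisor determines $\Ch(F)$.

\subsubsection{Proof of Theorem \ref{main}, (2) and (3)}
The main task is to find regular functions on $\cM$. The total space of the dual of $\cB F$ is a finite cover of a projective space. We show that this cover is generated by a function $f$ of bounded degree whose Taylor coefficients satisfy
\[
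c_{q\nu}=c_\nu^{\,q},
\]
where $q$ is a fixed power of $p$. In a flat family over a valuation ring these coefficients are bounded, and the relation then forces them to be integral. So the coefficients of the characteristic polynomial of $f$ are affine coordinates, up to a finite ambiguity. Koll\'ar's theorem on finite equivalence relations \cite{Kol} removes the ambiguity.

The action of the Cartier operator on Taylor coefficients is familiar from the geometric proof of Christol's theorem \cite{Bri}. Our way of producing $f$ is borrowed from the theory of adjoint linear systems \cite{Kee,Sch}.

\section{Background and preliminary observations}

\subsection{Recollection of families}

A \emph{test ring} is the integral closure $V$ of $\kappa[[t]]$ in an algebraic closure $K$ of $\kappa((t))$, where $\kappa\supset k$ is algebraically closed. It is a valuation ring of rank one with residue field $\kappa$. Every discrete valuation ring over $k$ is dominated by a test ring. So test rings detect specializations and properness in $\Perf$. Recall also that a universal homeomorphism in $\Perf$ is an isomorphism.

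We use the following facts.

\begin{enumerate}[(F1)]
\item The category of ULA complexes commutes with filtered colimits of base rings. Families, and their morphisms, descend along \'etale covers and proper surjections \cite[Proposition 1.8]{HS}.
\item Let $V$ be a valuation ring with algebraically closed fraction field $K$, and let $Y$ be separated and finitely presented over $V$. Restriction along $j\colon Y_K\to Y$ is an equivalence from ULA complexes to $\rD^b_c(Y_K)$, with inverse $j_*$. If the generic fibre of a ULA complex is perverse, so are all its fibres \cite[Theorems 1.7 and 1.9]{HS}.
\item Over a normal integral base, restriction of families to the generic fibre is fully faithful \cite[Theorem 1.10]{HS}.
\item Let $S\in\Perf$ be integral. Over a dense open subset of $S$, a given constructible complex is ULA, and a given direct image or internal Hom commutes with base change \cite{Del}. Hence, given families $F,F'$, we can replace $S$ by an integral \'etale $S$-scheme so that $\Hom(F,F')\to\Hom(F_s,F'_s)$ is bijective for every geometric point $s$. These groups are finite.
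\end{enumerate}

The next lemma is a form of a theorem of Orgogozo \cite{Org}.

\begin{lem}\label{alteration}
Let $S\in\Perf$ be integral, let $\Omega$ be an algebraic closure of $k(S)$, and let $F$ be a perverse sheaf on $X_\Omega$. Then $F$ is the geometric generic fibre of a family over a normal alteration of $S$.
\end{lem}

\begin{proof}
Consider the quasi-compact space of valuation rings $V$ of $\Omega$ with a centre on $S$. By (F2) and (F1), each $V$ contains a finitely generated $k$-algebra $A$ over which $F$ has a ULA model. The condition $V\supset A$ is open, so finitely many algebras $A_i$ suffice. Choose a finite extension $E$ of $k(S)$ which contains the $A_i$, and over which the identifications between the models are defined.

The generators of the $A_i$ define an $E$-point of $S\times\prod\bbP^1$. Let $S'$ be the normalization in $E$ of its closure. Every point of $S'$ is the centre of some $V$, so $S'$ is covered by open subsets mapping to the $\Spec A_i$. The pullbacks of the models are families by (F2), and they glue by (F3) and (F1).
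\end{proof}

For Chow varieties we refer to \cite[I.3]{KolRC}. We only use that $\Chow(K)$ is the set of effective $(n-1)$-cycles on $Q_K$, that specialization of points is specialization of cycles, and that the universal support is closed in $\Chow\times Q$.

\begin{lem}\label{graph}
Let $S\in\Perf$. Suppose given maps $\gamma\colon S(K)\to\Chow(K)$ which are functorial in $K$ and commute with specialization along test rings. Then $\gamma$ is induced by a unique morphism $S\to\Chow$.
\end{lem}

\begin{proof}
The residue fields of $S$ are perfect, so $\gamma(s)$ is rational over $k(s)$. Let $S'\subset S\times\Chow$ be the closure of the points $(\eta,\gamma(\eta))$, where $\eta$ runs over the generic points of $S$. It is proper and surjective over $S$. Each of its points is reached from a generic point along a test ring, and so has the form $(s,\gamma(s))$. Thus $S'\to S$ is a universal homeomorphism, and the perfection of $S'$ is the graph of the required morphism.
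\end{proof}

\subsection{Recollection of characteristic cycles}

Let $F$ be perverse on $X_K$. The cycle $CC(F)$ is effective with support $SS(F)$ \cite[Proposition 5.14]{Sai}, and its formation commutes with extension of $K$. Let $C\subset\rT^*X_K$ be a conical cycle of dimension $\dim X$. We write $\widetilde C$ for the projectivization of its inverse image in $\rT^*\bbP|_{X_K}$. Then $\Ch(F)=\widetilde{CC(F)}$ by \cite[Lemma 5.13]{Sai}.

Let $p_1\colon Q\to\bbP$ and $p_2\colon Q\to\check\bbP$ be the projections, and put
\[
\cR F=p_{2*}p_1^*F,\qquad D(F)=p_{2*}\Ch(F).
\]
So $\cR$ is the Radon transform without its shift, and $D(F)$ is a divisor on $\check\bbP_K$. The following is a variant of \cite[Theorem 1.7]{B}.

\begin{lem}\label{injective}
The map $C\mapsto p_{2*}\widetilde C$ is injective on conical cycles of dimension $\dim X$.
\end{lem}

\begin{proof}
Put $e=\dim X$, and let $C,C'$ be irreducible cones of dimension $e$, possibly equal. For a linear form $h$, the condition $(x,[h])\in\widetilde C$ says that the $1$-jet of $h|_X$ at $x$ lies in $C\otimes\cO(1)$. This subset has codimension $e+1$ in the total space of $1$-jets. By the surjectivity of (\ref{jets}), the triples $(x,y,H)$ with $x\ne y$, $(x,H)\in\widetilde C$ and $(y,H)\in\widetilde{C'}$ form a set of dimension at most $2e+n-2(e+1)=n-2$.

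Since $\dim\widetilde C=n-1$, a general point of $\widetilde C$ is therefore the only point of $\widetilde C\cup\widetilde{C'}$ in its fibre under $p_2$. Hence $p_2(\widetilde C)$ is a divisor, and it equals $p_2(\widetilde{C'})$ only if $C=C'$.
\end{proof}

A linear subspace $L\subset\bbP_K$ is \emph{transversal} to $\gamma\in\Chow(K)$ if the support of $\gamma$ contains no point $(x,H)$ with $x\in L\subset H$. The non-transversal hyperplanes form a set of dimension at most $n-1$. The non-transversal subspaces of codimension two form a set of dimension at most $2n-3$. In both cases a general subspace is transversal.

For a complex $E$ on a smooth curve over $K$ and a closed point $t$, put
\[
a_t(E)=\rk E+\Sw_tE-\chi(E_t),
\]
where the generic rank and the Swan conductor are alternating sums.

\begin{lem}\label{pencil}
For a general line $\fl\subset\check\bbP_K$, and for the geometric generic line,
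\[
D(F)\cdot\fl=-\sum_t a_t(\cR F|_\fl)\,[t].
\]
Moreover $\deg F=\deg D(F)$, and this number is positive if $F\neq0$.
\end{lem}

\begin{proof}
We may assume that the axis $L$ of $\fl$ is transversal to $\Ch(F)$, and that $p_2^{-1}(\fl)$ meets $\Ch(F)$ in finitely many points $(x,H)$. Then $x\notin L$ at these points. The variety $p_2^{-1}(\fl)$ is the blow-up of $\bbP$ along $L$. Its projection $g$ to $\fl$ is locally acyclic for $p_1^*F$ away from the points $(x,H)$ \cite[Theorem 3.2]{B}.

At such a point the Milnor formula \cite[Theorem 5.9]{Sai} says that the total dimension of the vanishing cycles is $-(CC(F),dg)_x$. Near $x$, the variety $p_2^{-1}(\fl)$ is the projectivization of the section $dg$. So $(CC(F),dg)_x$ is the local intersection number of $\Ch(F)$ with $p_2^{-1}(\fl)$. Proper base change and the projection formula give the first assertion.

We have $\chi(\fl,\cR F)=\chi(X_K,F)+\chi(X_K\cap L,F)$. By the Grothendieck-Ogg-Shafarevich formula the same number equals $2\chi(X_K\cap H,F)+\deg D(F)$, for general $H$. Hence $\deg F=\deg D(F)$. Positivity follows from Lemma \ref{injective}.
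\end{proof}

\subsection{An exact version of the Brylinski-Radon transform}

Let $T$ be the projective space of pairs $(h,h')$ of linear forms on $\bbP$, taken up to a common scalar. Its dimension is $r=2n+1$. Let $T^\circ\subset T$ be the locus where $h,h'$ are linearly independent; its complement has codimension $n$. In $\bbP\times T^\circ$ consider
\[
I_0=\bbP\times T^\circ,\quad I_1=\{h=0\},\quad I_1'=\{h'=0\},\quad I_2=I_1\cap I_1'.
\]
These are smooth over $\bbP$, and smooth and proper over $T^\circ$. Let $u,u'$ be the inclusions of the complements of $I_1,I_1'$, and let $\pi_1,\pi_2$ be the projections of $\bbP\times T^\circ$. For $F\in\rD^b_c(X_S)$ define
\[
\cB F=\pi_{2*}(\pi_1^*F\otimes\cK)\in\rD^b_c(T^\circ_S),\qquad \cK=u_*\Lambda\otimes u'_!\Lambda .
\]
The kernel $\cK$ is formed over $k$, so $\cB$ commutes with base change in $S$.

Let $A_0,A_1,A_1',A_2$ be the direct images on $T^\circ_S$ of the restrictions of $\pi_1^*F$ to $I_0,I_1,I_1',I_2$. Up to shift, $A_1$, $A_1'$ and $A_2$ are pullbacks of Brylinski-Radon transforms of $F$. By purity,
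\begin{equation}\label{pieces}
\cB F\ \text{ is an iterated extension of }\ A_0,\ A_1[-1],\ A_1'[-1],\ A_2[-2].
\end{equation}
If $F$ is ULA over $S$, then so are these four complexes, and hence so is $\cB F$.

\begin{lem}\label{exact}
Let $F$ be perverse on $X_K$.
\begin{enumerate}[(a)]
\item $\cB F[r]$ is perverse.
\item The geometric generic stalk $\omega(F)$ of $\cB F$ is a vector space of dimension $\deg F$. The functor $\omega$ is exact and faithful.
\item $\cB F$ is a local system on the open set where $\{h=0\}$, $\{h'=0\}$ and their intersection are transversal to $\Ch(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $G=\pi_1^*F[r]$. Relative purity for the smooth pairs $(I_0,I_1)$ and $(I_1',I_2)$ over $\bbP$ gives
\[
G\otimes\cK\simeq u'_!u'^*(u_*u^*G)\simeq u_*u^*(u'_!u'^*G).
\]
This complex is perverse, because $u$ and $u'$ are affine open immersions. The morphisms $\pi_2u$ and $\pi_2u'$ are affine. By Artin vanishing \cite[4.1.1 and 4.1.2]{BBDG}, $(\pi_2u)_*$ is right $t$-exact and $(\pi_2u')_!$ is left $t$-exact. This proves (a).

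The dimension of $\omega(F)$ is given by (\ref{pieces}). Exactness follows from (a), and faithfulness then follows from Lemma \ref{pencil}. Over the open set in (c), each pair $\bbP\leftarrow I\to T^\circ$, with $I$ one of the four varieties above, is $SS(F)$-transversal. By the definition of singular support, $I\to T^\circ$ is locally acyclic there for the pullback of $F$. So the complexes in (\ref{pieces}) are lisse on that set.
\end{proof}

It follows from (b) that in a family over an integral base $S\in\Perf$, the degree is constant on a dense open subset.

\section{Proof of Theorem \ref{main}, (1)}

Let $V$ be a test ring, with fraction field $K$ and residue field $\kappa$. Let $\xi$ be the generic point of $T_\kappa$, and let $\cO_{(\xi)}$ be the strict henselization of $T_V$ at $\xi$. This is a valuation ring with divisible value group and separably closed residue field. The absolute Galois group $\Gamma$ of its fraction field is therefore a pro-$p$ group.

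Let $A$ be a complex on $T^\circ_V$ which is ULA over $V$. Then $A=j_*A_K$ by (F2). As $\ell\neq p$, the stalk of $\mathcal H^i(A)$ at $\xi$ is the space of $\Gamma$-invariants in its geometric generic stalk. In particular, for a family $F$ over $V$,
\begin{equation}\label{invariants}
\omega(F_\kappa)=\omega(F_K)^\Gamma .
\end{equation}

\begin{prop}\label{specialization}
Let $F$ be a family over $V$. Then $\deg F_\kappa\le\deg F_K$, and the following are equivalent.
\begin{enumerate}[(a)]
\item $\deg F_\kappa=\deg F_K$.
\item $\Gamma$ acts trivially on $\omega(F_K)$.
\item $\Ch(F_\kappa)$ is the specialization of $\Ch(F_K)$.
\end{enumerate}
\end{prop}

\begin{proof}
The inequality and the equivalence of (a) and (b) follow from (\ref{invariants}). By Lemma \ref{pencil}, (c) implies (a). We now assume (b) and prove (c).

\medskip\noindent\emph{Claim 1:} The complexes $A_0$, $A_1$ and $A_2$ are lisse near $\xi$.

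\noindent\emph{Proof:} For $A_0$ this holds because $F$ is ULA and $X$ is proper. The perverse cohomology sheaves of a Brylinski-Radon transform of $F_K$ are constant outside degree zero \cite[Theorem 4.7]{PS}. So $\Gamma$ acts trivially on the generic stalk of $\mathcal H^i(A_e)$ for $i\neq-e$, and similarly for $A_1'$. Let $W_1,W_1',W_2$ be the three remaining generic stalks. By (\ref{pieces}), in the Grothendieck group of representations of $\Gamma$,
\[
[\omega(F_K)]=[W_1]+[W_1']+[W_2]+b\,[\Lambda]\qquad\text{for some integer }b.
\]
Hence all constituents of $W_1$, $W_1'$ and $W_2$ are trivial. These representations are semisimple because $\Gamma$ is pro-$p$, so they are trivial. The cohomology sheaves of $A_1$ and $A_2$ are thus constant on $\Spec\cO_{(\xi)}$. This proves the claim.

\medskip
The complex $A_1$ is the pullback of $\cR F$ along a smooth surjection $T^\circ\to\check\bbP$. So $\cR F$ is lisse near the generic point of $\check\bbP_\kappa$. The family $F$ and these lisseness properties descend to a finite extension $V_0\subset V$ of $\kappa[[t]]$ which is a discrete valuation ring. Let $\cO_0$ be the strict henselization of $T_{V_0}$ at $\xi$, again a discrete valuation ring. The pencil spanned by $h,h'$ is a line $\fl\simeq\bbP^1_{\cO_0}$ in $\check\bbP_{\cO_0}$. Put $E=\cR F|_\fl$.

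\medskip\noindent\emph{Claim 2:} $E$ is locally acyclic over $\cO_0$.

\noindent\emph{Proof:} The complex $E$ is lisse near the generic point of the closed fibre, so its vanishing cycles have finite support. By the blow-up formula, the direct image of $E$ on $\Spec\cO_0$ is an extension of $A_2[-2]$ by $A_0$. It is lisse by Claim 1. By proper base change the complex of vanishing cycles has zero cohomology. Having finite support, it is zero.

\medskip
We now apply the theorem of Deligne and Laumon (\cite[Th\'eor\`eme 5.1.1]{Lau}; see also \cite[Proposition 2.16]{Sai}). For a complex on a smooth proper relative curve over a trait, locally acyclic and lisse at the generic point of the closed fibre, it says that the divisor $\sum a_t[t]$ commutes with specialization.

The two geometric fibres of $\fl$ are generic lines of $\check\bbP_K$ and $\check\bbP_\kappa$. By Lemma \ref{pencil}, $D(F_\kappa)$ and the specialization of $D(F_K)$ have the same intersection with the generic line of $\check\bbP_\kappa$. They are therefore equal. The operations $C\mapsto\widetilde C$ and $p_{2*}$ commute with specialization. By Lemma \ref{injective}, $CC(F_\kappa)$ is the specialization of $CC(F_K)$, and (c) follows.
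\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (1)]
The degree is generically constant on every irreducible closed subset of $S$, and it can only drop under specialization. So it is lower semicontinuous. It is locally constant if and only if it is constant along every test ring. The remaining assertion now follows from Proposition \ref{specialization} and Lemma \ref{graph}.
\end{proof}

\section{Proof of Theorem \ref{main}, (2): preliminary results}

\subsection{Charts and framings}\label{charts}

Consider the pairs $(\gamma,(h,h'))\in\Chow\times T^\circ$ for which $\{h=0\}$, $\{h'=0\}$ and their intersection are transversal to $\gamma$. They form an open subset of $\Chow\times T$ which surjects onto $\Chow$. So every closed point of $\Chow$ has an affine open neighbourhood $B$ for which we can choose the following data:
\begin{itemize}
\item homogeneous coordinates $x_0,\dots,x_r$ on $T$, with origin $o=(1:0:\dots:0)$;
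\item a homogeneous form $\Delta\in\cO(B)[x_0,\dots,x_r]$ of positive degree with $\Delta(1,0,\dots,0)=1$, such that $U=\{\Delta\neq0\}\subset T_B$ lies in the above open subset.
\end{itemize}
We may also assume that $\deg p_{2*}\gamma$ has a constant value $m$ on $B$. These data are fixed until the end of Section \ref{representability}.

\begin{lem}\label{lisse}
Let $S$ be in $\Perf$, or the spectrum of a test ring. Let $F$ be a flat family over $S$ whose cycles lie in $B$. Then $\cV(F):=\cB F|_{U_S}$ is a local system of rank $m$.
\end{lem}

\begin{proof}
Lisseness can be checked on specialization maps, so we may assume $S=\Spec V$ with $V$ a test ring. By Lemma \ref{exact}, $\cB F$ is a local system of rank $m$ on $U_K$. By Proposition \ref{specialization} it is unramified at $\xi$. Both facts descend to a discrete valuation ring $V_0\subset V$ finite over $\kappa[[t]]$. By Zariski-Nagata purity the local system extends to $U_{V_0}$. The extension is ULA, so over $V$ it agrees with $\cB F$ by (F2).
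\end{proof}

A \emph{framed family} is a pair $(F,\alpha)$, where $F$ is as in the lemma and $\alpha\colon\Lambda^m\simeq\cV(F)|_{o\times S}$ is a trivialization. Over $K$ we speak of a \emph{framed sheaf}. Let $\cN(S)$ be the set of isomorphism classes of framed families over $S\in\Perf$.

\begin{lem}\label{diagonal}
Let $(F,\alpha)$ and $(F',\alpha')$ be framed families over $S\in\Perf$. The set $S_1$ of points where their geometric fibres are isomorphic is closed. If $S_1=S$, there is a unique isomorphism between them.
\end{lem}

\begin{proof}
Passing to a closed subset, we may assume that the two morphisms $S\to B$ agree. On a geometric fibre, a morphism compatible with the framings is unique and is an isomorphism, since $\omega$ is exact and faithful. By (F2), $S_1$ is stable under specialization.

To see that $S_1$ is closed, it remains to show that if $S$ is integral and $S_1$ is dense, then $S_1$ contains the generic point. By (F4) we may assume that every morphism $F_s\to F'_s$ extends to a morphism $F\to F'$. The matrix of the latter with respect to the framings is constant on $S$. Taking $s\in S_1$ gives the result.

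Uniqueness over $S$ can be checked on the normalization by (F1), and then at the geometric generic points by (F3). Suppose $S_1=S$. The isomorphisms at the geometric generic points extend, by (F3), over a normal scheme finite and surjective over $S$. The result descends to $S$ by uniqueness and (F1).
\end{proof}

By (F1) and Lemma \ref{diagonal}, $\cN$ is a sheaf for \'etale covers and for proper surjections.

\subsection{A bound on the ramification}

Put $d=|\Lambda|^m$, and number the elements of the dual of $\Lambda^m$. A \emph{marked cover} over $K$ is a finite \'etale cover of degree $d$ of a neighbourhood of $o$ in $T_K$, with a numbering $y_1,\dots,y_d$ of the points above $o$. We identify marked covers which are isomorphic over a smaller neighbourhood.

A marked cover extends by normalization to a finite morphism $\pi\colon Y\to T_K$, with $Y$ normal and possibly disconnected. Let $\Ram_Y$ be the Weil divisor of zeros of $\pi^*\Omega^r_T\to\Omega^r_Y$ on the smooth locus of $Y$. For a framed sheaf, let $Y(F,\alpha)$ be the marked cover given by the total space of the dual of $\cV(F)$.

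\begin{lem}\label{different}
There is an integer $c\ge1$, depending only on $B$, with the following property. If $(F,\alpha)$ is a framed sheaf over $K$, $b=\Ch(F)$ and $Y=Y(F,\alpha)$, then $\Ram_Y\le c\,\pi^*\dv\Delta_b$.
\end{lem}

\begin{proof}
\emph{Claim 1:} There is an integer $\sigma\geq 0$, depending only on $B$, which bounds the Swan conductors of $\cV(F)$ on a general line $\fl\subset T_K$.

\noindent\emph{Proof:} A general line lies in $T^\circ$, and $\cB F|_\fl[1]$ is perverse. Hence $a_t(\cB F|_\fl)\geq\Sw_t(\cB F|_\fl)$ for all $t$. By the Grothendieck-Ogg-Shafarevich formula, the sum of the Swan conductors is at most $2m-\chi(\fl,\cB F)$.

Let $G$ be the pullback of $F$ to $\bbP\times\fl$. By (\ref{pieces}), $\chi(\fl,\cB F)$ is a signed sum of four numbers $\chi(I,G)$. Here $I$ is $\bbP\times\fl$, or one of two general divisors of bidegree $(1,1)$, or their intersection. These are general linear sections for the Segre embedding, so they are properly transversal to $SS(G)$. By Saito's pullback and index formulas \cite[Theorems 7.6 and 7.13]{Sai}, $\chi(I,G)$ is, up to sign, the intersection number of $CC(G)$ with the conormal bundle of $I$.

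The two cones meet only in the zero section. So this number can be computed with their closures in the projective completion of the cotangent bundle. It therefore depends only on the class of $\Ch(F)$ in the Chow group of $Q$. This class takes finitely many values on $B$, which proves the claim.

\medskip
The upper ramification groups of index greater than $\sigma$ act trivially on $\cV(F)|_\fl$, and hence on the fibres of $Y$. By the conductor-discriminant formula, the normalization of $\pi^{-1}(\fl)$ has different exponent at most $c_0=d(\sigma+1)$ over $\fl$ at every point.

Choose $r$ general points of $T_K$, and take their span as the hyperplane at infinity. Choose affine coordinates $z_1,\dots,z_r$ whose axes point towards these points. Then the bound $c_0$ holds on a general line parallel to any axis. Let $A$ be the coordinate ring of $\pi^{-1}(\bbA^r)$, and regard $\Delta_b$ as a polynomial in $z$. The derivations $\partial_i=\partial/\partial z_i$ act on $A[1/\Delta_b]$.

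\medskip\noindent\emph{Claim 2:} $\Delta_b^{c_0}\,\partial_iA\subset A$.

\noindent\emph{Proof:} Let $g\in A$, and let $\fl$ be a general affine line parallel to the $i$-th axis. On the normalization of $\pi^{-1}(\fl)$, the function $dg/dz_i$ has poles of order at most $c_0$, and only at zeros of $\Delta_b$. So the coefficients of the characteristic polynomial of $\Delta_b^{c_0}\partial_ig$, which lie in $K[z,1/\Delta_b]$, are regular on $\fl$.

The point at infinity of $\fl$ is not on $\{\Delta_b=0\}$. Hence $\fl$ meets every component of this hypersurface in a general point of that component. It follows that the coefficients are polynomials. Thus $\Delta_b^{c_0}\partial_ig$ is integral over $K[z]$, and so lies in $A$.

\medskip
At the generic point of a divisor of $\Spec A$, the sheaf $\Omega^r_Y$ is generated by a form
\[
dg_1\wedge\dots\wedge dg_r=\det(\partial_ig_j)\,dz_1\wedge\dots\wedge dz_r,\qquad g_j\in A.
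\]
By Claim 2, $\Delta_b^{rc_0}\det(\partial_ig_j)$ is regular. Also $\pi$ is \'etale above the generic point of the hyperplane at infinity. The lemma follows with $c=rc_0$.
\end{proof}

We replace $\Delta$ by $\Delta^c$, which does not change $U$. From now on $\Ram_Y\leq\pi^*\dv\Delta_b$. Let $\delta$ be the degree of $\Delta$. We set $x_0=1$, so that $\Delta$ becomes a polynomial in $x=(x_1,\dots,x_r)$ with constant term $1$.

\subsection{A key proposition}

Fix a power $q=p^a$ of $p$ and distinct elements $\lambda_1,\dots,\lambda_d\in\bbF_q$. Call a power series $\sum_\nu c_\nu x^\nu$ \emph{Cartier-fixed} if $c_{q\nu}=c_\nu^{\,q}$ for every multi-index $\nu$.

\begin{lem}\label{cartier}
On every marked cover $\pi\colon Y\to T_K$ there is a rational function $f$ such that
\begin{enumerate}[(a)]
\item the poles of $f$ are bounded by $\Ram_Y$;
\item $f(y_i)=\lambda_i$ for all $i$;
\item the Taylor series of $f$ at each $y_i$ is Cartier-fixed.
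\end{enumerate}
\end{lem}

\begin{proof}
Let $\Theta$ be the sum of the $r+1$ coordinate hyperplanes of $T$, and let $\Theta_0$ be the one at infinity. The form $\theta=d\log x_1\wedge\dots\wedge d\log x_r$ has divisor $-\Theta$. Let $W$ be the finite-dimensional space of functions satisfying (a). Multiplication by $\theta$ identifies $W$ with the space of $r$-forms on $Y$ with poles bounded by $\pi^*\Theta$.

Let $\cC$ be the Cartier operator on rational $r$-forms \cite[Section 1.3]{BK}. It is additive, it satisfies $\cC(g^p\eta)=g\,\cC(\eta)$, and it preserves regularity at smooth points. So for any divisor $E$, it sends forms with poles bounded by $pE$ to forms with poles bounded by $E$. In particular it acts on $W$. On Taylor series at $y_i$ it is given by
\begin{equation}\label{taylor}
\cC\Big(\sum c_\nu x^\nu\,\theta\Big)=\sum c_{p\nu}^{1/p}x^\nu\,\theta .
\end{equation}
Thus (c) says that $f$ is fixed by $\cC^a$. Let $\mathrm{ev}\colon W\to K^d$ be evaluation at the $y_i$. By (\ref{taylor}), it intertwines $\cC$ with the operation of taking $p$-th roots of all coordinates.

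We claim that $\mathrm{ev}$ is surjective. The divisor $\pi^*\Theta_0$ is ample. So for $e\gg0$ there is a form $g\theta$ with poles bounded by $\pi^*(\Theta+(p^e-1)\Theta_0)$ and with arbitrarily prescribed values $g(y_i)$. Its poles are bounded by $p^e\pi^*\Theta$. Hence $\cC^e(g\theta)$ defines an element of $W$, and its values are $g(y_i)^{1/p^e}$. This proves the claim.

Since $K$ is algebraically closed, $W$ is the direct sum of a subspace on which the semilinear operator $\cC^a$ is nilpotent and a subspace spanned by fixed vectors. The map $\mathrm{ev}$ kills the first summand. So the fixed vectors map onto an $\bbF_q$-subspace of $\bbF_q^d$ which spans $K^d$. This subspace must be $\bbF_q^d$, and it contains $(\lambda_1,\dots,\lambda_d)$.
\end{proof}

Consider polynomials
\[
\Phi=w^d+\phi_1(x)w^{d-1}+\dots+\phi_d(x),\qquad\deg\phi_i\le i\delta,\qquad\Phi(0,w)=\prod_i(w-\lambda_i).
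\]
By Hensel's lemma, $\Phi$ has unique power series roots $w_i(x)$ with $w_i(0)=\lambda_i$. Their coefficients are polynomials in the coefficients of $\Phi$.

\begin{defn}
Let $Z\in\Perf$ be the scheme of pairs $z=(b,\Phi)$, with $b\in B$, such that all the series $w_i/\Delta_b$ are Cartier-fixed. It is closed in the perfection of an affine space over $B$, and so it is affine.

For $z\in Z(K)$, let $U'_z\subset\bbA^r_K$ be the neighbourhood of $o$ on which $\Delta_b$ and the discriminant of $\Phi$ are invertible. The equation $\Phi=0$ defines a marked cover $Y_z\to U'_z$. We say that $z$ \emph{represents} a framed sheaf $(F,\alpha)$ if $b=\Ch(F)$ and $Y_z\simeq Y(F,\alpha)$.
\end{defn}

\begin{prop}\label{key}
\leavevmode
\begin{enumerate}[(a)]
\item Every framed sheaf over $K$ is represented by a point of $Z(K)$.
\item Let $(F,\alpha)$ be a framed family over a test ring $V$, and let $z\in Z(K)$ represent its generic fibre. Then $z\in Z(V)$, and the reduction of $z$ represents the special fibre.
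\end{enumerate}
\end{prop}

\begin{proof}
(a) Apply Lemma \ref{cartier} to $Y=Y(F,\alpha)$. By Lemma \ref{different}, $w=\Delta_bf$ is a section of $\pi^*\cO(\delta)$. Its characteristic polynomial $\Phi$ therefore satisfies the degree bounds, and $z=(b,\Phi)$ lies in $Z$. Near $o$, the function $w$ defines a map $Y\to Y_z$ of finite \'etale covers. It is bijective above $o$, hence an isomorphism.

(b) By Theorem \ref{main}, (1) in the form of Proposition \ref{specialization}, we have $b\in B(V)$. By Lemma \ref{lisse}, the total space of the dual of $\cV(F)$ is a finite \'etale cover $\mathcal Y$ of $\Spec V[x,1/\Delta_b]$. The marked points are sections over $V$. So regular functions on $\mathcal Y$ have Taylor series in $V[[x]]$ along them.

The rational function $w$ on $\mathcal Y_K$ is integral over $K[x]$, hence regular. So $t^ew$ is regular on $\mathcal Y$ for some $e$. As $\Delta_b$ is a unit of $V[[x]]$, we obtain
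\[
w_i/\Delta_b=\sum c_\nu x^\nu\in t^{-e}V[[x]].
\]
For every $j\geq0$ we have $c_\nu^{\,q^j}=c_{q^j\nu}\in t^{-e}V$. Since $V$ has rank one, this forces $c_\nu\in V$. Thus all the $w_i$ lie in $V[[x]]$, and $\Phi=\prod(w-w_i)$ has coefficients in $V$. This shows that $z\in Z(V)$.

Now $\mathcal Y$ and $\{\Phi=0\}$ are finite \'etale over a neighbourhood of the section $o$ in the normal scheme $\bbA^r_V$. They are generically isomorphic, compatibly with the markings. So they are isomorphic over that neighbourhood, and in particular on its special fibre.
\end{proof}

\section{Proof of Theorem \ref{main}, (2) and (3)}

\subsection{Recovering the sheaf from the cover}

Let $z\in Z(K)$. The functor $F\mapsto\cB F|_{U'_z}$ on $\rD^b_c(X_K)$ has the right adjoint $A\mapsto\pi_{1*}\mathcal Hom(\cK,\pi_2^!A)$, where now $\pi_1,\pi_2$ are the projections of $X_K\times U'_z$. Let $G_z\in\rD^b_c(X_K)$ be the value of this adjoint on $\pi_*\Lambda$, where $\pi\colon Y_z\to U'_z$.

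\begin{lem}\label{embedding}
If $z$ represents $(F,\alpha)$, then $F$ is isomorphic to a perverse subsheaf of $\cpH^0(G_z)$.
\end{lem}

\begin{proof}
A section of $\cV(F)$ is a function on the total space of its dual. This gives an injection $\cB F|_{U'_z}\to\pi_*\Lambda$, and by adjunction a morphism $F\to G_z$. Let $F_0$ be the kernel of $F\to\cpH^0(G_z)$. Then $F_0\to G_z$ factors through ${}^p\tau_{\le-1}G_z$. So $\cB F_0\to\pi_*\Lambda$ factors through $\cB({}^p\tau_{\le-1}G_z)$.

By Lemma \ref{exact}, the generic stalk of the last complex lies in negative degrees. The map from $\omega(F_0)$ to the generic stalk of $\pi_*\Lambda$ is therefore zero. It is also injective, since $\omega$ is exact. Hence $\omega(F_0)=0$ and $F_0=0$.
\end{proof}

The next lemma uses the finiteness of $\Lambda$. For Jordan-H\"older series in families, see also \cite{Zur}.

\begin{lem}\label{subsheaves}
Let $S\in\Perf$ be integral and $G\in\rD^b_c(X_S)$. After replacing $S$ by an integral \'etale $S$-scheme, there are finitely many families $F_i$ over $S$ with the following property. For every geometric point $s$, every perverse subsheaf of $\cpH^0(G_s)$ is isomorphic to some $F_{i,s}$.
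\end{lem}

\begin{proof}
We replace $S$ freely by integral \'etale $S$-schemes. By (F4) and (F2), we can spread out the perverse truncations of the generic fibre, and so assume that $G$ is a family. We construct finitely many morphisms of families $F_i\to G$ whose fibres are injective and give all subsheaves of all the $G_s$. We argue by induction on the length of the geometric generic fibre.

Spread out a Jordan-H\"older series of that fibre, and let $E_j$ be the graded pieces. We may assume that all $E_{j,s}$ are simple. Indeed, the geometric generic fibre of $E_j$ is the image of $\iota_!\sL[e]\to\iota_*\sL[e]$, where $\iota$ is an affine immersion of a smooth irreducible variety of dimension $e$ and $\sL$ is an irreducible local system. By (F4) this description persists on nearby fibres. The Galois cover trivializing $\sL$ has geometrically irreducible fibres over a dense open set, so $\sL$ stays irreducible there.

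By (F4) we may assume $\Hom(E_j,G)=\Hom(E_{j,s},G_s)$ for all $j$ and $s$. There are finitely many non-zero morphisms $E_j\to G$, and they are injective on all fibres. Every non-zero subsheaf of $G_s$ contains the image of one of them. We conclude by applying the induction hypothesis to their cokernels.
\end{proof}

\begin{prop}\label{cover}
There is a proper morphism $Z'\to Z$ in $\Perf$, and a framed family over $Z'$, such that:
\begin{enumerate}[(a)]
\item for every $y\in Z'(K)$, the image of $y$ in $Z$ represents the fibre at $y$;
\item if $z\in Z(K)$ represents $(F,\alpha)$, then $(F,\alpha)$ is the fibre at some point of $Z'(K)$ above $z$.
\end{enumerate}
Moreover, each point of $Z(k)$ represents only finitely many framed sheaves.
\end{prop}

\begin{proof}
The last assertion follows from Lemma \ref{embedding}, and Lemma \ref{subsheaves} with $S=\Spec k$. For the rest, let $Z_1\subset Z$ be an irreducible closed subset. By noetherian induction it suffices to construct $Z'$ proper over $Z_1$ which satisfies (a), and which satisfies (b) over a dense open subset of $Z_1$.

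By (F4), over a dense open subset of $Z_1$ the $G_z$ are the fibres of one complex. Lemmas \ref{embedding} and \ref{subsheaves} give an integral \'etale $Z_1$-scheme $S$ and finitely many families $F_i$ over $S$. Every sheaf represented by the image $z(s)=(b(s),\Phi_s)$ of a geometric point $s$ is one of the $F_{i,s}$.

We now prune this list, shrinking $S$ as needed. We may assume that the $F_i$ are flat. For each $i$, the closed condition $\Ch(F_{i,s})=b(s)$ may be assumed to hold everywhere or nowhere. We discard $F_i$ in the second case. After a finite \'etale cover of $S$, all the $\cV(F_i)|_{o\times S}$ are constant, and we list all their framings $\alpha$.

For each pair $(F_i,\alpha)$, consider the scheme of isomorphisms between $Y(F_i,\alpha)$ and $\{\Phi=0\}$. It is finite \'etale over the union of the $U'_{z(s)}$, and the markings give it a section above $o$. The two marked covers are isomorphic at $s$ exactly when the component of the geometric fibre through this section has degree one. Geometric components spread out from the generic fibre. So this condition too may be assumed to hold everywhere or nowhere, and we discard the pair in the second case.

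We are left with finitely many framed families over $S$, whose fibres at $s$ are exactly the framed sheaves represented by $z(s)$. Fix one of them, $(F,\alpha)$. By Lemma \ref{alteration} there is a normal alteration $S'\to Z_1$, with $k(S')\supset k(S)$, and a family $F'$ over $S'$ with generic fibre $F_{k(S')}$.

\medskip\noindent\emph{Claim:} $\Ch(F'_s)=b(s)$ for every geometric point $s$ of $S'$.

\noindent\emph{Proof:} Choose a test ring $V$ joining the generic point of $S'$ to the image of $s$. The polynomial $\Phi$ has coefficients in $V$, and its discriminant is a unit along $o$. So $\{\Phi=0\}$ is \'etale above $\xi$. Its generic fibre is the total space of the dual of $\cV(F'_K)$. Hence $\Gamma$ acts trivially on $\omega(F'_K)$, and Proposition \ref{specialization} gives the claim.

\medskip
So $F'$ is flat, with cycles in $B$. The framing extends, since $\cV(F')|_{o\times S'}$ is a local system on a normal scheme. By Proposition \ref{key}, (b), the resulting framed family satisfies (a). It agrees with $(F,\alpha)$ over a dense open subset of $S'$, and after shrinking $S$ this open subset maps onto $S$. We take for $Z'$ the disjoint union of the schemes $S'$ attached to the remaining pairs. Then (b) holds over the image of $S$ in $Z_1$.
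\end{proof}

\subsection{Representability}\label{representability}

\begin{prop}\label{affine}
The functor $\cN$ is represented by an affine scheme $N\in\Perf$.
\end{prop}

\begin{proof}
Proposition \ref{cover} gives a morphism $Z'\to\cN$. Let $S\to\cN$ be any framed family. By Lemma \ref{diagonal}, $S\times_\cN Z'$ is a closed subscheme of $S\times Z'$. It surjects onto $S$, by Proposition \ref{key}, (a) and Proposition \ref{cover}, (b).

It is also proper over $S$. Indeed, let $V$ be a test ring over $S$, and let $y\in Z'(K)$ have the same framed sheaf as the generic point of $V$. The image of $y$ in $Z$ represents this sheaf, so it lies in $Z(V)$ by Proposition \ref{key}, (b). Since $Z'\to Z$ is proper, $y\in Z'(V)$.

Let $Z'\to Z''\to Z$ be the Stein factorization. The scheme $Z''$ is finite over $Z$, hence affine. Consider a fibre of $Z'\to Z''$ over a $k$-point. Only finitely many framed sheaves occur at its $k$-points, each on a closed subset. The fibre is connected, so only one occurs. Hence $Z'\times_{Z''}Z'\subset Z'\times_\cN Z'$, and the morphism $Z'\to\cN$ descends to $Z''$.

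For every $S\to\cN$, the closed subscheme $S\times_\cN Z''$ of $S\times Z''$ is the image of $S\times_\cN Z'$. It is thus proper, affine and surjective over $S$, and so finite over $S$. In particular $Z''\times_\cN Z''$ is a finite equivalence relation on $Z''$.

It defines a finite set-theoretic equivalence relation on an affine model $Z_0$ of $Z''$ of finite type over $k$. In characteristic $p$ such a relation has a geometric quotient \cite[Theorem 6]{Kol}. This is a finite surjection $Z_0\to N_0$ whose geometric fibres are the equivalence classes. The quotient is affine by Chevalley's theorem, and of finite type by the Artin-Tate lemma. Let $N$ be its perfection.

We have $Z''\times_NZ''=Z''\times_\cN Z''$, so the morphism $Z''\to\cN$ descends to $N$. For every $S\to\cN$, the projection $S\times_\cN N\to S$ is finite and bijective on geometric points. It is therefore an isomorphism in $\Perf$. Hence $N\simeq\cN$.
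\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (2) and (3)]
By (F1), $\cM$ is a stack, and by part (1) it maps to $\Chow$. Let $\cM_B$ be the inverse image of a chart $B$ from Section \ref{charts}. By Lemma \ref{lisse}, $\cN\to\cM_B$ is a torsor under the finite group $\GL_m(\Lambda)$. So $\cM_B=[N/\GL_m(\Lambda)]$ by Proposition \ref{affine}. The charts cover $\Chow$. Hence $\cM$ is a Deligne-Mumford stack, separated over $\Chow$ and so over $k$. This proves (2).

The coarse space of $\cM_B$ is the spectrum of the ring of invariants of $\cO(N)$. This ring is the perfection of a finitely generated $k$-algebra, and its formation commutes with localization on $B$. So these spaces glue to a coarse moduli scheme $M$, affine over $\Chow$.

Over a connected component of $\Chow$, choose a coherent subsheaf of $\Ch_*\cO_M$ containing generators up to perfection on each of finitely many charts. The algebra it generates defines a scheme, affine and of finite type over a projective scheme, whose perfection is the corresponding part of $M$. Such a scheme is quasi-projective. This proves (3).
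\end{proof}

\subsection{Corollaries and examples}

\begin{proof}[Proof of Corollary \ref{descent}]
The projection $X\times S\to S$ is $SS(G)$-transversal, so $G$ is ULA over $S$. Since $S$ is smooth, $F=G[-\dim S]$ has perverse fibres (see the discussion after \cite[Theorem 1.9]{HS}). For dimension reasons, each component of $SS(G)$ is the product of a component of $C$ with $\rT^*_SS$. So the inclusion of any geometric fibre is properly transversal. By \cite[Theorem 7.6]{Sai}, $CC(F_s)$ does not depend on $s$.

Thus $F$ is flat, and its cycles lie in one chart $B$. Let $S'$ be a connected component of its torsor of framings. A regular function on $S'$ has a characteristic polynomial with coefficients in $H^0(S,\cO_S)=k$, and so is constant. The morphism from the perfection of $S'$ to the affine scheme $N$ is therefore constant. This means that $F_{S'}$ is pulled back from $X$.
\end{proof}

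\begin{proof}[Proof of Corollary \ref{extension}]
Necessity follows from Theorem \ref{main}, (1). By (F3) the converse is local on $S$, so we may assume that $S$ maps to a chart $B$. By Zariski-Nagata purity, the torsor of framings over $S_0$ extends to a torsor $S'\to S$. Since $S'$ is normal and $N$ is affine, the equivariant morphism $S'\times_SS_0\to N$ extends to $S'$. This gives the required morphism $S\to[N/\GL_m(\Lambda)]$.
\end{proof}

In the two examples below we assume that $\Lambda$ contains the $p$-th roots of unity. We write $\sL_\psi(f)$ for the Artin-Schreier sheaf of a function $f$, and $j$ for the inclusion of affine space in projective space.

\begin{example}\label{fibres}
Let $X=\bbP^1$, and let $e\geq2$ be prime to $p$. Consider
\[
F_a=j_!\sL_\psi\Big(x^e+\sum_{0<i<e,\ p\nmid i}a_ix^i\Big)[1].
\]
\'Etale locally near infinity, the polynomial equals $\tau^{-e}$ for a relative coordinate $\tau$. So the $F_a$ form a flat family with constant characteristic cycle, and the singular support on the total space has the form required in Corollary \ref{descent}. The $F_a$ are pairwise non-isomorphic. Hence the fibres of $\Ch\colon M\to\Chow$ have unbounded dimension. Substituting a non-constant function for $a_1$ shows that Corollary \ref{descent} fails for every $S$ with $H^0(S,\cO_S)\neq k$.
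\end{example}

\begin{example}\label{nonflat}
Let $X=\bbP^2$ and $F_a=j_!\sL_\psi(a_1x_1+a_2x_2)[2]$ for $a\in\bbA^2$. By Lemma \ref{alteration}, the generic member extends to a family over a normal alteration $S$ of the projective plane $\bbP^2\supset\bbA^2$. We claim that this family is zero above the line at infinity.

Take a test ring $V$ joining the generic point to a point above that line. After a linear change of coordinates over $V$ we have $a=(a_1,0)$ with $a_1\notin V$. Let $\mu\colon\bbA^1_v\times X\to X$ be the action by translations in $x_1$. Then $\mu^*F_a\simeq\sL_\psi(a_1v)\boxtimes F_a$. By (F2), the same relation holds between the special fibres of the ULA extensions. The cover $y^p-y=a_1v$ has inseparable residue extension at the generic point of $\bbA^1_\kappa$, so the special fibre of $\sL_\psi(a_1v)$ is generically zero. Hence a general translate of $F_\kappa$ is zero, and the claim follows.

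Suppose now that a morphism from $S$ to a scheme is constant on isomorphism classes. Take an affine neighbourhood of the image of the zero sheaf. The complement of its inverse image maps to a closed subset of $\bbP^2$ which misses a line, hence to a finite set. Every regular function on the part of $S$ lying over the complement of a finite set is constant. So the morphism is constant, although the $F_a$ are pairwise non-isomorphic. Thus arbitrary families on $\bbP^2$ admit no coarse moduli scheme.
\end{example}

By Example \ref{nonflat}, limits of perverse sheaves do not carry enough information to compactify $M$. We leave the following problem open.

\begin{question}
Can one add data to a perverse sheaf so as to obtain a modular projective compactification of each component of $M$?
\end{question}

\begin{thebibliography}{BBDG}

\bibitem[B87]{B87} A.~Beilinson, \emph{On the derived category of perverse sheaves}, Lecture Notes in Math. 1289 (1987), 27--41.

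\bibitem[B16]{B} A.~Beilinson, \emph{Constructible sheaves are holonomic}, Selecta Math. 22 (2016), 1797--1819.

\bibitem[BBDG]{BBDG} A.~Beilinson, J.~Bernstein, P.~Deligne and O.~Gabber, \emph{Faisceaux pervers}, Ast\'erisque 100, second edition, 2018.

\bibitem[Bri]{Bri} A.~Bridy, \emph{Automatic sequences and curves over finite fields}, Algebra Number Theory 11 (2017).

\bibitem[BK]{BK} M.~Brion and S.~Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[Bry]{Br} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986), 3--134.

\bibitem[Del]{Del} P.~Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in SGA $4\frac12$, Lecture Notes in Math. 569 (1977).

\bibitem[HPT]{HPT} P.~Haine, M.~Porta and J.-B.~Teyssier, \emph{The derived moduli of perverse sheaves}, arXiv:2606.27790.

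\bibitem[HS]{HS} D.~Hansen and P.~Scholze, \emph{Relative perversity}, Comm. Amer. Math. Soc. 3 (2023); numbering as in arXiv:2109.06766.

\bibitem[Har]{Har} D.~Harbater, \emph{Moduli of $p$-covers of curves}, Comm. Algebra 8 (1980).

\bibitem[HT]{HT} H.~Hu and J.-B.~Teyssier, \emph{Estimates for Betti numbers and relative Hermite-Minkowski theorem for perverse sheaves}, arXiv:2502.11060.

\bibitem[HY]{HY} H.~Hu and E.~Yang, \emph{Relative singular support and the semi-continuity of characteristic cycles for \'etale sheaves}, Selecta Math. 24 (2018).

\bibitem[Kee]{Kee} D.~Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. 130 (2008).

\bibitem[K96]{KolRC} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[K11]{Kol} J.~Koll\'ar, \emph{Quotients by finite equivalence relations}, with an appendix by C.~Raicu, in Current Developments in Algebraic Geometry, MSRI Publ. 59 (2011).

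\bibitem[LP]{LP} E.~Lampetti and M.~Pernice, \emph{(Quasi-)affineness of perverse character varieties}, arXiv:2605.25069.

\bibitem[Lau]{Lau} G.~Laumon, \emph{Semi-continuit\'e du conducteur de Swan (d'apr\`es P.~Deligne)}, Ast\'erisque 82--83 (1981), 173--219.

\bibitem[Org]{Org} F.~Orgogozo, \emph{Modifications et cycles proches sur une base g\'en\'erale}, Int. Math. Res. Not. (2006).

\bibitem[PS]{PS} D.~Patel and K.~V.~Shuddhodan, \emph{Brylinski-Radon transformation in characteristic $p>0$}; numbering as in the arXiv version of July 2023.

\bibitem[Pr]{Pr} R.~Pries, \emph{Equiramified deformations of covers in positive characteristic}, arXiv:math/0403056.

\bibitem[Sai]{Sai} T.~Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017), 597--695.

\bibitem[SFFK]{SFFK} W.~Sawin, A.~Forey, J.~Fres\'an and E.~Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. 36 (2023).

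\bibitem[Sch]{Sch} K.~Schwede, \emph{A canonical linear system associated to adjoint divisors in characteristic $p>0$}, J. Reine Angew. Math. 696 (2014).

\bibitem[TY1]{TY1} F.~Tonini and T.~Yasuda, \emph{Moduli of formal torsors}, arXiv:1709.01705.

\bibitem[TY2]{TY2} F.~Tonini and T.~Yasuda, \emph{Moduli of formal torsors II}, arXiv:1909.09276.

\bibitem[Zh]{Zh} J.~Zhang, \emph{Moduli of certain wild covers of curves}, arXiv:1904.03763.

\bibitem[Zur]{Zur} B.~Zurbuchen, \emph{Spreading out perverse sheaves}, arXiv:2610.06707.

\end{thebibliography}

\end{document}
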